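\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\U}{{\rm U}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
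\newcommand{\Umod}{\U\text{-}\mathbf{mod}}
\newcommand{\tK}{\widetilde K}
\newcommand{\git}{/\!\!/}

\begin{document}

\title[The equivariant Serre problem]{The equivariant Serre problem and\\ the K-theory of rings of invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex reductive group, possibly finite or disconnected. We prove that all $G$-vector bundles on all $G$-modules are trivial if and only if $G$ is abelian, and that every nonabelian $G$ has a non-linearisable action on an affine space. We also show that the Quillen--Suslin theorem fails for rings of invariants, even stably: $K_0(\C[V]^G)=\Z$ for all $V$ if and only if the identity component of $G$ is a torus. The proofs use a formula for the Grothendieck group of equivariant modules with prescribed fibres. It holds for quantum groups as well, and we apply it to quantum symmetric algebras.
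\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

By the theorem of Quillen and Suslin, algebraic vector bundles on affine space are trivial. The \emph{equivariant Serre problem} asks the same question in the presence of a reductive group $G$: is every $G$-vector bundle on a $G$-module $V$ isomorphic to $V\times W$ for some $G$-module $W$? The total space of such a bundle is an affine space, so the question is closely tied to the linearisation of reductive group actions. For bundles whose fibre at the origin is a trivial $G$-module, it becomes Serre's problem for the ring of invariants $\C[V]^G$.

Bass and Haboush \cite{BH1,BH2} showed that every $G$-vector bundle on $V$ becomes trivial on adding a suitable trivial one, and they computed all the equivariant K-groups of $V$. Lehrer and Zhang \cite{LZ} extended this computation to quantum symmetric algebras, and asked whether a form of Serre's conjecture holds for those algebras.

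The first nontrivial bundles were found by Schwarz \cite{Sch}. Knop \cite{Kn} produced examples for every connected nonabelian group, and Kraft and Schwarz \cite{KS} studied modules with one dimensional quotient in depth. Examples for certain finite groups, among them dihedral groups, are due to Masuda, Moser-Jauslin and Petrie \cite{MMP1,MP}; see also \cite{FM} and the survey \cite{Kr}. In the other direction, the answer is positive for abelian groups \cite{MMP2}. That result rests on Gubeladze's theorem \cite{Gu}, by which projective modules over the invariant rings of such groups are free. To our knowledge two questions have remained open: whether any nonabelian group shares this property, and whether a ring $\C[V]^G$ can have a projective module which is not free.

In this paper we answer both questions. We show that the equivariant Serre problem has a negative answer for \emph{every} nonabelian reductive group, and in particular for every nonabelian finite group (Theorem \ref{serre}). It follows from the construction that each of these groups has a non-linearisable action on an affine space (Theorem \ref{linear}).

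For rings of invariants, we prove that $K_0(\C[V]^G)$ is uncountable for suitable $V$ whenever the identity component $G^0$ is nonabel-ian, and that it is always $\Z$ when $G^0$ is a torus (Theorem \ref{invariants}). A first example is the algebra of covariants of the binary quartic,
\[
\C[f,h,t,i,j]/(t^2+4h^3-if^2h+jf^3),
\]
which has projective modules that are not even stably free.

The common source of these results is Theorem \ref{localisation}. It identifies the reduced Grothendieck group of bundles whose fibres involve only a given set of simple modules with the reduced $K_1$-group of a quotient category. The idea of presenting a bundle as the kernel of a surjection of trivial bundles, and of reading off an invariant in a quotient of an endomorphism ring, is due to Masuda and Petrie \cite{MP}. The computation of equivariant $K_1$ in \cite{BH2,LZ} shows that automorphisms of trivial bundles cannot affect this invariant. The problem then becomes one of finding nilpotent endomorphisms with nonzero trace, which we solve using character theory. The same formula applies to quantum groups, and we give both positive and negative answers to the equivariant form of the question in \cite{LZ} (Theorem \ref{quantum}).

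For nonsolvable finite groups, Theorems \ref{serre} and \ref{linear} depend on the classification of finite simple groups, through \cite{KLS}. We do not know whether projective $\C[V]^G$-modules are free, rather than just stably free, when $G$ is finite and nonabelian.

The paper is arranged as follows. Section \ref{modules} develops the K-theory of modules with prescribed fibres. Section \ref{groups} treats the Serre and linearisation problems, Section \ref{rings} rings of invariants, and Section \ref{qsa} quantum symmetric algebras.

\section{Equivariant modules with prescribed fibres}\label{modules}

This section treats groups and quantum groups together.

\subsection{Graded module algebras}
Let $\U$ be either a complex reductive group, with $\Bbbk=\C$, or a quantum group $\U_q(\fg)$, with $\Bbbk=\C(q)$. Write $\Umod$ for the semisimple category of finite dimensional modules, which are rational in the first case and of type $(1,\dots,1)$ in the second. Let $A=\bigoplus_{d\ge0}A_d$ be a graded $\U$-module algebra with $A_0=\Bbbk$ and all $A_d$ in $\Umod$.

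An equivariant $A$-module is \emph{free} if it is isomorphic to $A\otimes W$ for some $W$ in $\Umod$. Let $\cF$ be the category of the modules $A\otimes W$, and $\cP$ the category of their direct summands. These summands are precisely the finitely generated equivariant modules which are projective over $A$; see \cite{BH1} and \cite[Corollary 3.4]{LZ}. Throughout, $\Hom$ and $\End$ between such modules refer to equivariant $A$-linear maps. The spaces
\[
\Hom(A\otimes X,A\otimes Y)=\Hom_\U(X,A\otimes Y)
\]
are graded. The \emph{fibre} of $P$ is $\overline P=P/A_+P$.

\begin{definition}
The algebra $A$ has the \emph{Serre property} if every object of $\cP$ is free.
\end{definition}

When $\U=G$ and $A=\C[V]$, this says that all $G$-vector bundles on $V$ are trivial. In that case morphisms $A\otimes X\to A\otimes Y$ are the equivariant polynomial maps $V\to\Hom_\C(X,Y)$.

We assume in this section that
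\begin{equation}\label{K}
A\otimes-:\ K_i(\Umod)\longrightarrow K_i(\cP)\quad\text{is an isomorphism for } i=0,1.
\end{equation}
This holds for $A=\C[V]$ by \cite{BH2,Th}, and for Noetherian quantum symmetric algebras by \cite[Theorem 5.3]{LZ}. Exact sequences in $\cP$ split. Hence $K_1(\cP)=K_1(\cF)$ is the classical group generated by automorphisms, with the relations coming from composition and direct sum. We use the classical $K_1$ for all additive categories.

\subsection{A localisation theorem}
Fix a set $\Omega$ of isomorphism classes of simple $\U$-modules. Let $\cP_\Omega$ consist of the direct summands of those $A\otimes W$ for which all constituents of $W$ lie in $\Omega$. Let $\tK_0(\cP_\Omega)$ be the kernel of the fibre map $K_0(\cP_\Omega)\to K_0(\Umod)$. It vanishes if $A$ has the Serre property. If $\Omega$ contains only the trivial module, then $\cP_\Omega$ is equivalent to the category of finitely generated projective $A^\U$-modules, and
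\[
K_0(A^\U)=\Z\oplus\tK_0(\cP_\Omega).
\]

Let $\cB=\cB_\Omega$ be the quotient of $\cF$ by the morphisms which factor through an object of $\cP_\Omega$. This is a graded category. Its degree zero part $\cB_0$ is equivalent to the category of $\U$-modules with no constituent in $\Omega$. Taking degree zero terms gives a splitting $K_1(\cB)=K_1(\cB_0)\oplus\tK_1(\cB)$.

\begin{theorem}\label{localisation}
There is an isomorphism $\partial:\tK_1(\cB)\to\tK_0(\cP_\Omega)$.
\end{theorem}

\begin{proof}
Let $\beta$ be an automorphism of $F$ in $\cB$, and lift it to $b\in\End(F)$. For some $c$, the map $1-bc$ factors through $\cP_\Omega$. So there is $\pi:Q\to F$, with $Q$ in $\cP_\Omega$, such that
\[
(b,\pi):F\oplus Q\longrightarrow F
\]
is a split surjection. This surjection is invertible modulo maps which factor through $\cP_\Omega$. The identity map of its kernel $P$ therefore factors through $\cP_\Omega$, whence $P$ is in $\cP_\Omega$. Put
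\begin{equation}\label{boundary}
\partial\beta=[P]-[Q]\in K_0(\cP_\Omega).
\end{equation}

Adjoining a second map $\pi':Q'\to F$ replaces $P$ by $P\oplus Q'$, so \eqref{boundary} is independent of $\pi$. It is independent of $b$, because $(b+\pi'\iota,\pi,\pi')$ and $(b,\pi,\pi')$ differ by an automorphism of $F\oplus Q\oplus Q'$. It is clearly additive for direct sums. It is additive for composition, since
\[
(b'b,\,b'\pi,\,\pi')=(b',\pi')\circ\big((b,\pi)\oplus1_{Q'}\big)
\]
has kernel isomorphic to $P\oplus P'$. We obtain a complex
\[
K_1(\cF)\longrightarrow K_1(\cB)\stackrel{\partial}{\longrightarrow}K_0(\cP_\Omega)\longrightarrow K_0(\cP),
\]
and we claim that it is exact.

If $\partial\beta=0$, we may enlarge $Q$ so that it is free and $P\cong Q$. Then $(b,\pi)$ is the first row of an automorphism of $F\oplus Q$, whose class in $K_1(\cB)$ is that of $\beta$. If $P,Q$ in $\cP_\Omega$ have the same class in $K_0(\cP)$, then $F\oplus Q\cong F\oplus P$ for some free $F$. The first row $(b,\pi)$ of this isomorphism has kernel $P$, and $b$ is invertible in $\cB$. This proves the claim.

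By \eqref{K}, the image of the first map is $K_1(\cB_0)$, and the kernel of the last map is $\tK_0(\cP_\Omega)$.
\end{proof}

\subsection{Traces and nilpotent endomorphisms}
By an \emph{$\Omega$-trace of degree $d>0$} we mean a family of linear maps $\tau$ from the spaces $\End(F)$, $F$ in $\cF$, to a fixed vector space, with the following properties:
\begin{enumerate}
\item $\tau$ vanishes in degrees other than $d$;
\item $\tau(\alpha\alpha')=\tau(\alpha'\alpha)$ for all $\alpha:F\to F'$ and $\alpha':F'\to F$;
\item $\tau=0$ on $\End(F)$ if $F$ is in $\cP_\Omega$.
\end{enumerate}
Such a family descends to $\cB$. If $\beta$ is an automorphism in $\cB$ with degree zero term $\beta_0$, then $\log(\beta_0^{-1}\beta)$ is defined as a formal sum of homogeneous terms. By (2) and the Campbell--Hausdorff formula,
\begin{equation}\label{log}
\beta\longmapsto\tau\big(\log(\beta_0^{-1}\beta)\big)
\end{equation}
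is a homomorphism on $K_1(\cB)$.

\begin{corollary}\label{criterion}
Let $\tau$ be an $\Omega$-trace of degree $d$, and let $\varphi\in\End(F)_d$ be nilpotent in $\cB$. If $\tau(\varphi)\neq0$, then $c\mapsto\partial\exp(c\varphi)$ embeds the additive group $\Bbbk$ in $\tK_0(\cP_\Omega)$.
\end{corollary}

\begin{proof}
The homomorphism \eqref{log} sends $\exp(c\varphi)$ to $c\,\tau(\varphi)$. Now apply Theorem \ref{localisation}.
\end{proof}

\begin{example}\label{linear-trace}
Let $L$ be simple, and let $\Omega(L)$ consist of all the other simple modules. Write the degree one term of an endomorphism of $A\otimes W$ as a matrix relative to a decomposition of $W$ into simple modules, and add the diagonal entries belonging to the copies of $L$. This gives an $\Omega(L)$-trace of degree one with values in $\End(A\otimes L)_1$. Indeed, in a homogeneous product of degree one, one factor has degree zero and so has scalar entries. This trace is the identity on $\End(A\otimes L)_1$.
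\end{example}

In the commutative case, nilpotence may be tested on closed orbits. Recall that the stabiliser $G_v$ of a point with closed orbit is reductive.

\begin{proposition}\label{nilpotent}
Let $A=\C[V]$, and let $\varphi:V\to\End_\C(X)$ be an equivariant polynomial map. For $v\in V$, let $X^\varphi_v$ be the sum of the generalised eigenspaces of $\varphi(v)$ with nonzero eigenvalue. Suppose that whenever $Gv$ is closed, every simple $G_v$-submodule of $X^\varphi_v$ occurs in the restriction of a member of $\Omega$. Then $\varphi$ is nilpotent in $\cB$.
\end{proposition}

\begin{proof}
Let $F=A\otimes X$, and let $F'$ be the $A$-submodule generated by all simple $G$-submodules of $F$ of type in $\Omega$. It is finitely generated, and so it is the image of an object of $\cP_\Omega$. Since $F$ is projective, an endomorphism of $F$ is zero in $\cB$ if and only if it induces zero on $M=F/F'$.

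Suppose that $\varphi$ is not nilpotent on $M$. As $M$ is generated by the image of $X$, $\varphi$ is not nilpotent on the finitely generated $A^G$-module $\Hom_G(X,M)$. By the Nullstellensatz, applied to the algebra of operators $A^G[\varphi]$, there is $c\in\C^\times$ such that $\varphi-c$ is not surjective on this module. Thus $M'=M/(\varphi-c)M$ is nonzero, and its support contains a closed orbit $Gv$.

The fibre $\sigma$ of $M'$ at $v$ is a nonzero quotient of $X^\varphi_v$. The restriction of $M'$ to $Gv$ is $\Ind_{G_v}^G\sigma$. Being a quotient of $M$, it has no constituent in $\Omega$. By Frobenius reciprocity $\Hom_{G_v}(W,\sigma)=0$ for all $W\in\Omega$, contrary to hypothesis.
\end{proof}

\section{The Serre problem for reductive groups}\label{groups}

\subsection{The main theorems}
In this section $G$ is a complex reductive group, which need not be connected.

\begin{theorem}\label{serre}
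Every $G$-vector bundle on every $G$-module is trivial if and only if $G$ is abelian.
\end{theorem}

\begin{theorem}\label{linear}
If $G$ is nonabelian, it has a faithful algebraic action on an affine space which is not isomorphic to a linear action.
\end{theorem}

The positive half of Theorem \ref{serre} is the main result of \cite{MMP2}. The remaining assertions are proved in Section \ref{proofs}. In every case the base of our bundle is a submodule $V$ of $\End_\C(L)$, for a simple $G$-module $L$. For connected groups the natural choice is the adjoint module, which is the base used in \cite{Kn}.

\subsection{Groups with central commutators}
These groups lead to quantum planes. The following lemma is an instance of a construction of Stafford \cite{St}.

\begin{lemma}\label{plane}
Let $\Lambda=\Bbbk\langle x,y\rangle/(xy-\omega yx)$, where $\omega\ne0,1$. The map $\Lambda^2\to\Lambda$, $(s,t)\mapsto(1+x)s+(1+y)t$, is surjective, and its kernel is not a free right $\Lambda$-module.
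\end{lemma}

\begin{proof}
The image contains $(1+x)(1+y)-(1+y)(1+\omega x)=(1-\omega)x$, and therefore $1$. Suppose that the kernel is free; it then has rank one. Pairs of degree at most $2$ form a space of dimension $12$, which is mapped to a space of dimension $10$. Since $\Lambda$ is a graded domain, it follows that the generator $(s,t)$ has degree at most $1$.

The equations in degrees $2$ and $0$ give $s=a+cy$ and $t=-a-c\omega x$. The equation in degree $1$ then gives $a=c\omega$ and $a=c$. Hence $(s,t)=0$, a contradiction.
\end{proof}

\begin{proposition}\label{class2}
If $G$ is nonabelian and its commutators are central, there is a nontrivial $G$-vector bundle on a $G$-module of dimension two. The action on its total space is not linearisable.
\end{proposition}

\begin{proof}
Choose a simple module $L$, and $g,h\in G$ whose images $a,b$ in $GL(L)$ do not commute. Commutators act on $L$ by scalars. So $ab=\omega ba$ with $\omega\neq1$, and $G$ acts by conjugation on the lines $\C a$ and $\C b$ through characters $\chi_a$ and $\chi_b$. Let $V=\C a\oplus\C b$, $A=\C[V]$, and let $x,y:V\to\End_\C(L)$ be the two projections.

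By Schur's lemma, the $\chi_a^i\chi_b^j$-eigenspace of $\End_\C(L)$ is $\C a^ib^j$. Hence $\End(A\otimes L)$ has basis $\{x^iy^j\}$, and is the algebra $\Lambda$ of Lemma \ref{plane}. Let $P$ be the kernel of $(1+x,1+y):(A\otimes L)^2\to A\otimes L$. Its fibre is $L$, and $\Hom(A\otimes L,P)$ is not free over $\Lambda$. Thus $P$ is not free.

The commutator of $g$ and $h$ acts trivially on $V$, and by $\omega$ on the fibres. Its fixed locus in the total space is therefore the zero section, whose normal bundle is $P$. For a linear action this normal bundle would be equivariantly trivial.
\end{proof}

\subsection{Two lemmas on characters}

\begin{lemma}\label{simple}
Let $S$ be a nonabelian finite simple group. There is an $\Aut(S)$-orbit $\Sigma$ of nontrivial irreducible characters such that no character induced from a proper subgroup has all its constituents in $\Sigma$.
\end{lemma}

\begin{proof}
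Suppose first that $S$ is not $P\Omega_8^+(2)$ or $P\Omega_8^+(3)$. By \cite[Theorem 5.1]{KLS}, there are $s_1,s_2\in S$ such that $\alpha_1(s_1)$ and $\alpha_2(s_2)$ generate $S$ for all $\alpha_1,\alpha_2\in\Aut(S)$. In particular $s_1$ and $s_2$ lie in different $\Aut(S)$-orbits. The orbit sums $\Theta$ of irreducible characters form an orthogonal basis of the $\Aut(S)$-invariant functions on $S$. Hence
\[
\sum_\Theta\frac{\Theta(s_1)\overline{\Theta(s_2)}}{\langle\Theta,\Theta\rangle}=0.
\]
The trivial character contributes $1$. So there is a nontrivial orbit $\Sigma$ whose sum $\Theta$ is nonzero at both $s_1$ and $s_2$.

Let $\chi$ be induced from a subgroup $H$, with all constituents in $\Sigma$. The average of $\chi$ over $\Aut(S)$ is a positive multiple of $\Theta$. Thus $\chi$ is nonzero at some $\alpha_1(s_1)$ and at some $\alpha_2(s_2)$. Then $H$ contains conjugates of both elements, and $H=S$.

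For the two exceptions, let $\Sigma$ consist of the Steinberg character. It is invariant, and nonzero on all semisimple elements, so the subgroup $H$ must meet every semisimple class. Both groups have three conjugacy classes of subgroups of order $5$. Hence $|H|$ is divisible by $25\cdot7$ in the first case and by $25\cdot7\cdot13$ in the second. No maximal subgroup has such an order \cite{Atlas}.
\end{proof}

\begin{lemma}\label{base}
Let $N$ be a closed normal subgroup of $G$ with no nontrivial finite abelian quotient. Let $L$ be a simple $G$-module on which $N$ does not act by scalars. Then $\End_\C(L)$ has a simple submodule $V\not\cong L$ with $V^N=0$.
\end{lemma}

\begin{proof}
Suppose not. Then $\End_\C(L)$ is a sum of $N$-trivial modules and at least one copy of $L$, and its self-duality gives $L\cong L^*$. So every nontrivial $N$-constituent of a tensor power of $L$ occurs in $L$. By Clifford's theorem these constituents have a common dimension $d$.

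The image of $N$ in $GL(L)$ thus has only finitely many simple modules. It is therefore finite, of order $1+rd^2$ for some $r\geq1$. Since $d$ divides this order, $d=1$ and the image is abelian. This is a contradiction.
\end{proof}

\subsection{Construction of nilpotent endomorphisms}
Let $\FF$ be a finite field and $C\ne1$ a subgroup of $\FF^\times$ which generates $\FF$ as a ring. We call $\FF\rtimes C$ a group of \emph{affine type}.

\begin{proposition}\label{pairs}
Assume one of the following:
\begin{enumerate}
\item $G^0$ is not central in $G$;
\item $G$ is finite and has a nonabelian minimal normal subgroup;
\item $G$ is of affine type.
\end{enumerate}
Then there are simple modules $L$ and $V\subset\End_\C(L)$ such that the inclusion $\varphi\in\End(\C[V]\otimes L)_1$ is nilpotent in $\cB_{\Omega(L)}$. Unless $G\cong S_3$, they may be chosen so that either $V\not\cong L$, or $V\cong L$ and the bilinear map $(v,w)\mapsto\varphi(v)w$ is not symmetric.
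\end{proposition}

\begin{proof}
We verify the hypothesis of Proposition \ref{nilpotent}. It is vacuous at $v=0$. For $v\neq0$ with closed orbit, and a simple $G_v$-submodule $\sigma$ of $L^\varphi_v$, we must show that $\Ind_{G_v}^G\sigma$ is not a sum of copies of $L$.

(1) Choose $L$ on which $G^0$ does not act by scalars, and take $V$ from Lemma \ref{base} with $N=G^0$. The affine variety $Gv$ has positive dimension, so $\Ind_{G_v}^G\sigma$ is infinite dimensional. On the other hand, it contains $L$ with finite multiplicity.

(2) The minimal normal subgroup is a product $N$ of copies of a simple group $S$. Take $\Sigma$ from Lemma \ref{simple} and $\theta\in\Sigma$. Choose $L$ lying over $\theta\boxtimes\dots\boxtimes\theta$, and take $V$ from Lemma \ref{base}. By Clifford's theorem, the restriction of $L$ to any factor of $N$ has all its constituents in $\Sigma$. Some factor $S'$ does not fix $v$. By Mackey's formula, $\Ind_{G_v}^G\sigma$ contains $\Ind_{S'\cap G_v}^{S'}\sigma$ as an $S'$-module, and the latter has a constituent outside $\Sigma$.

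(3) Let $\psi$ be a nontrivial character of $\FF$, and put $\psi_u(z)=\psi(uz)$. The simple module $L=\Ind_\FF^G\psi$ has a basis $\{e_u\mid u\in C\}$ permuted by $C$, with $\FF$ acting on $e_u$ by $\psi_u$. Fix $\gamma\in C\setminus\{1\}$, and let $m_u$ be the matrix unit sending $e_u$ to $e_{\gamma u}$. The $m_u$ are permuted transitively by $C$ and have distinct weights $\psi_{(\gamma-1)u}$. So they span a simple module $V$.

An element $v=\sum v_um_u$ preserves the span of the vectors $e_{\gamma^iu}$, $i\in\Z$. It is nilpotent there unless $v_{\gamma^iu}\ne0$ for all $i$. In that case $\psi_z$ is trivial on $\FF\cap G_v$ for every $z$ in the additive group generated by the $(\gamma-1)\gamma^iu$. This group is $\FF_0u$, where $\FF_0$ is the subfield generated by $\gamma$, and it contains every $\gamma^iu$. Hence $\FF\cap G_v$ acts trivially on $L_v^\varphi$. Therefore $\sigma$ occurs in the restriction of a simple $G/\FF$-module, and such a module is not $L$.

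Finally, if $V\cong L$ in case (3), then $\varphi(e_a)e_u\neq0$ exactly when $a=(\gamma-1)u$. Symmetry would force $(\gamma-1)^2=1$, that is, $\gamma=2$. We can choose $\gamma\ne2$ unless $C=\{1,2\}$, and then $G\cong S_3$.
\end{proof}

\subsection{Proof of Theorems \ref{serre} and \ref{linear}}\label{proofs}
Let $G$ be nonabelian. For both theorems we may replace $G$ by a quotient. For Theorem \ref{linear}, if $N$ is the kernel of a non-linearisable action on $Z$, choose a $G$-module $Y$ which is faithful for $N$ and has $Y^N=0$. The action on $Z\times Y$ is faithful. It is not linearisable, since its $N$-fixed locus is $Z$.

If $G^0$ is not central, we are in case (1) of Proposition \ref{pairs}. If $G^0$ is central and $G/G^0$ is abelian, Proposition \ref{class2} applies. Otherwise we pass to a finite nonabelian quotient of least order, so that the commutator subgroup $G'$ is the unique minimal normal subgroup. If $G'$ is nonabelian, we are in case (2).

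If $G'$ is abelian, then by \cite[Lemma 12.3]{Is} there are two possibilities. Either $G$ is a $p$-group with central commutators, and Proposition \ref{class2} applies, or $G$ is a Frobenius group with elementary abelian kernel $G'$ and abelian complement. The complement then acts faithfully and irreducibly on $G'$, so $G$ is of affine type.

It remains to treat the groups of Proposition \ref{pairs}. Take $L,V,\varphi$ as there, and put $A=\C[V]$ and $\Omega=\Omega(L)$. By Corollary \ref{criterion} and Example \ref{linear-trace}, there is $P$ in $\cP_\Omega$ with
\begin{equation}\label{class}
[P]-[A\otimes\overline P]=\partial\exp(\varphi)\neq0\quad\text{in }K_0(\cP_\Omega).
\end{equation}
So $P$ is not free, which proves Theorem \ref{serre}.

For $S_3$, Theorem \ref{linear} is proved in \cite{FM}. In the other cases, let $Z$ be the total space of the bundle whose module of sections is $P$. It is an affine space by the Quillen--Suslin theorem. Suppose that $\Psi$ is an equivariant isomorphism from $Z$ to a $G$-module. After a translation and a linear change of coordinates, we may assume that $\Psi:Z\to V\oplus\overline P$ preserves the origin and has derivative the identity there. Along the zero section, $d\Psi$ is an isomorphism
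\[
(A\otimes V)\oplus P\longrightarrow(A\otimes V)\oplus(A\otimes\overline P).
\]

If $V\not\cong L$, then $A\otimes V$ is in $\cP_\Omega$, and this contradicts \eqref{class}. If $V\cong L$, let $J$ be the component $A\otimes V\to A\otimes V$ of $d\Psi$. It is the Jacobian matrix of the map $v\mapsto\pr_V\Psi(v,0)$, and it is invertible in $\cB$. By \eqref{boundary},
\[
\partial J=[A\otimes\overline P]-[P]=-\partial\exp(\varphi).
\]
Theorem \ref{localisation} and \eqref{log} now show that the linear term of $J$ is $-\varphi$. But the linear term of a Jacobian matrix is a symmetric bilinear map, by the equality of mixed partial derivatives. This contradicts the choice of $V$. \hfill$\square$

\section{Rings of invariants}\label{rings}

We now take $\Omega$ to consist of the trivial module alone.

\subsection{The Grothendieck group of a quotient}

\begin{theorem}\label{invariants}
Let $G$ be a complex reductive group.
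\begin{enumerate}
\item If $G^0$ is a torus, then $K_0(\C[V]^G)=\Z$ for every $G$-module $V$.
\item If $G^0$ is not a torus, there is a $G$-module $V_0$ such that $K_0(\C[V]^G)$ is uncountable for every $V$ containing $V_0$.
\end{enumerate}
\end{theorem}

Part (1) follows by combining \cite{CHWW} with known properties of Du Bois complexes. For part (2) we need a trace which vanishes on trivial modules.

Let $A=\C[V]$ and $\fg=\operatorname{Lie}(G)$. Contraction with the vector fields $v\mapsto\xi v$, $\xi\in\fg$, sends an invariant $1$-form on $V$ to an element of $(A\otimes\fg^*)^G$. Let $\mathcal T$ be the cokernel of this map. It is graded, if differentials of linear functions are given degree one. For $\varphi\in\End(A\otimes X)$, let $\tau(\varphi)\in\mathcal T$ be the class of the function
\[
(v,\xi)\longmapsto\tr_X\big(\xi\,\varphi(v)\big).
\]

\begin{lemma}\label{atiyah}
Each homogeneous component of $\tau$ of positive degree is an $\Omega$-trace.
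\end{lemma}

\begin{proof}
Clearly $\tau=0$ if $X$ is trivial. For $\alpha:A\otimes X\to A\otimes Y$ and $\alpha':A\otimes Y\to A\otimes X$, equivariance gives $\xi\alpha(v)-\alpha(v)\xi=d\alpha_v(\xi v)$. Hence
\[
\tr_Y(\xi\alpha\alpha')-\tr_X(\xi\alpha'\alpha)=\tr_Y\big(d\alpha(\xi v)\,\alpha'\big),
\]
which is the contraction of the invariant form $\tr_Y(d\alpha\cdot\alpha')$.
\end{proof}

\subsection{Examples}
Let $R_d$ denote the $SL_2$-module of binary forms of degree $d$.

\begin{example}\label{quartic}
\emph{Covariants of the binary quartic.} Let $G=SL_2$ and $V=R_1\oplus R_4$. Then $\C[V]^G$ is the hypersurface ring displayed in the introduction. Define $\varphi(p,f)$ to be the image of $p^2\otimes f$ under the projection
\[
R_2\otimes R_4\longrightarrow R_2\cong\mathfrak{sl}_2\subset\End_\C(R_1).
\]
If $\varphi(p,f)\ne0$, then $p\neq0$, and the stabiliser of $(p,f)$ is unipotent. If the orbit is also closed, the stabiliser is reductive and hence trivial. So $\varphi$ is nilpotent in $\cB$ by Proposition \ref{nilpotent}.

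The function $\tr(\xi\varphi)$ is nonzero, of bidegree $(2,1)$ in $(p,f)$. There is no nonzero invariant $1$-form of this bidegree, because $(R_1\otimes R_1\otimes R_4)^G=0$. Thus $\tau(\varphi)\neq0$. By Corollary \ref{criterion}, $K_0(\C[V]^G)$ contains $\Z\oplus\C$.
\end{example}

\begin{example}\label{three}
\emph{Three binary quartics.} Let $G=SO_3$, $X=R_4$ and $V=X^3$. The five dimensional module $X$ has an invariant quadratic form, and $\fg\subset\mathfrak{so}(X)$. Let $\pr:\mathfrak{so}(X)\to\fg$ be the orthogonal projection for the trace form. Using the Hodge star, put
\[
\eta=*(p_1\wedge p_2\wedge p_3)\in\wedge^2X=\mathfrak{so}(X),\qquad\varphi=5\pr(\eta)-\eta.
\]

Suppose that $v=(p_1,p_2,p_3)$ has closed orbit and nontrivial stabiliser, and that $\varphi(v)\neq0$. Choose a semisimple element $s\neq1$ of $G_v$, and a maximal torus $T$ containing it. Write $X=X_0\oplus X_1\oplus X_2$, where $X_j$ is spanned by the vectors of weight $\pm j$. The $p_i$ are linearly independent and fixed by $s$. So $s$ has order two, and the $p_i$ span $X_0\oplus X_2$. This span determines $s$, whence $G_v=\{1,s\}$.

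Let $J_j$ be the standard generator of rotations of the plane $X_j$, for $j=1,2$. Then $\eta(v)$ is a multiple of $J_1$, and $\operatorname{Lie}(T)$ is spanned by $J_1+2J_2$. Since $5\pr(J_1)=J_1+2J_2$, the operator $\varphi(v)$ is a multiple of $J_2$. Thus $X_v^\varphi=X_2$, on which $G_v$ acts trivially. By Proposition \ref{nilpotent}, $\varphi$ is nilpotent in $\cB$.

The function $\tr(\xi\varphi)=4\tr(\xi\eta)$ is nonzero, and is trilinear and alternating in $p_1,p_2,p_3$. Up to a scalar there is just one invariant trilinear form $t$ on $X$, and it is symmetric. The invariant $1$-forms of multidegree $(1,1,1)$ are therefore spanned by
\[
t(dp_1,p_2,p_3),\qquad t(p_1,dp_2,p_3),\qquad t(p_1,p_2,dp_3).
\]
They afford the permutation representation of $S_3$, which does not contain the sign character. Hence $\tau(\varphi)\neq0$, and again $K_0(\C[V]^G)$ contains $\Z\oplus\C$.
\end{example}

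\subsection{Proof of Theorem \ref{invariants}}
We shall transfer Example \ref{three} to other groups by a local argument. Write $NK_0(R)=K_0(R[t])/K_0(R)$. If $R$ is graded with $R_0=\C$, then $NK_0(R)=0$ implies $K_0(R)=\Z$. To see this, compose the homomorphism $R\to R[t]$, $\sum r_d\mapsto\sum r_dt^d$, with evaluation at $t=0$ and at $t=1$.

For a complex variety $Y$, let $\underline\Omega^j_Y$ be the $j$th Du Bois complex \cite{DB}. Its cohomology sheaves are coherent and are compatible with \'etale base change. Let $D(Y)$ be the union of the supports of the sheaves $\mathcal H^p(\underline\Omega^j_Y)$ with $p\geq1$ and $j\leq p$.

\begin{lemma}\label{NK}
Let $Y=\operatorname{Spec}R$ be a normal complex variety defined over $\overline\Q$. Then $NK_0(R)$ is zero if $D(Y)$ is empty, and uncountable otherwise.
\end{lemma}

\begin{proof}
For normal $R$, Corti\~nas, Haesemeyer, Walker and Weibel \cite{CHWW} proved that
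\[
NK_0(R)\cong\bigoplus_{p\geq1}H^p_{\rm cdh}(R,\Omega^p_{/\Q})\otimes_\Q t\Q[t].
\]
The cdh cohomology may be computed on a smooth proper hyperresolution defined over $\overline\Q$. On its terms, $\Omega^1_{/\Q}=\Omega^1_{/\C}\oplus(\cO\otimes_\C\Omega^1_{\C/\Q})$. Hence
\[
H^p_{\rm cdh}(R,\Omega^p_{/\Q})\cong\bigoplus_{j\leq p}\Gamma\big(Y,\mathcal H^p(\underline\Omega^j_Y)\big)\otimes_\C\Omega^{p-j}_{\C/\Q}.
\]
All the spaces $\Omega^i_{\C/\Q}$ are nonzero, and the lemma follows.
\end{proof}

Every quotient $V\git G$ is normal and defined over $\overline\Q$. If $G^0$ is a torus, then $V\git G^0$ is toric, and its Du Bois complexes have no higher cohomology sheaves \cite[Expos\'e V]{GNPP}. The Du Bois complexes of a quotient by a finite group are obtained by taking invariants \cite[\S5]{DB}. Thus $D(V\git G)$ is empty, which proves (1).

Otherwise $G$ has a subgroup $H$ isomorphic to $SL_2$ or $SO_3$. Embed the affine variety $G/H$ as a closed orbit $Gv$ in a $G$-module $V'$. Choose a $G$-module $V''$ whose restriction to $H$ contains $R_4^3$, and put $V_1=V'\oplus V''$.

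The slice module $Y=V_1/\fg v$ has $R_4^3$ as a direct summand. So $\C[R_4^3]^H$ is a retract of $\C[Y]^H$, and $K_0(\C[Y]^H)\neq\Z$ by Example \ref{three}. By Lemma \ref{NK}, the closed set $D(Y\git H)$ is nonempty. It is stable under scaling, and therefore contains the vertex.

By Luna's slice theorem \cite{Lu}, there is a map $Y\git H\to V_1\git G$ which is \'etale at the vertex. Hence $D(V_1\git G)$ is nonempty, and $NK_0(\C[V_1]^G)$ is uncountable. Take $V_0=V_1\oplus\C$. For any $V$ containing $V_0$, the ring $\C[V_0]^G=\C[V_1]^G[t]$ is a retract of $\C[V]^G$. This proves (2). \hfill$\square$

\section{Quantum symmetric algebras}\label{qsa}

We return to the setting of \cite{LZ}, with $\Bbbk=\C(q)$. Let $\cO(M(m,n))$ be the algebra of quantum $m\times n$ matrices, in which each row spans a copy of the natural $\U_q(sl_n)$-module. For the natural module $V$ of an orthogonal quantum group, let $S_q(V^m)$ be the $m$-fold braided tensor power of its quantum symmetric algebra $S_q(V)$. These algebras are described in \cite[\S5]{LZ}, where \eqref{K} is established for them.

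\begin{theorem}\label{quantum}
\begin{enumerate}
\item For $n\geq2$, the $\U_q(sl_n)$-module algebra $\cO(M(m,n))$ has the Serre property if and only if $m\leq n$.
\item For all $m,n\geq1$, the $\U_q(so_{2n+1})$-module algebra $S_q(V^m)$ does not have the Serre property.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The domain $A=\cO(M(m,n))$ is graded by the row degrees $(d_1,\dots,d_m)$, and each component has the same character as in the commutative case. Hence the morphism spaces of $\cF$ have the same Hilbert series as the classical modules of covariants.

Let $P$ be the image of an idempotent $e\in\End(A\otimes X)$, with degree zero term $e_0$. The element $u=ee_0+(1-e)(1-e_0)$ satisfies $eu=ue_0$ and has degree zero term $1$. If $m<n$, then $\End(A\otimes X)$ is finite dimensional. So $u$ is invertible and $P$ is free.

For $m=n$ we use a gluing argument, as in \cite{KS}. Here $A^\U=\Bbbk[\delta]$, where the quantum determinant $\delta$ is central, and all morphism spaces of $\cP$ are free $\Bbbk[\delta]$-modules of finite rank. Let $F=A\otimes\overline P$ and $d=\dim\overline P$. The element $u$ becomes invertible over $\Bbbk[[\delta]]$, and gives an isomorphism $\alpha\in\Hom(F,P)\otimes\Bbbk[[\delta]]$.

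Now $A[\delta^{-1}]$ is the coordinate algebra of quantum $GL_n$, and every $X$ lifts to a comodule over it. By the fundamental theorem of Hopf modules, $A[\delta^{-1}]\otimes X$ is a sum of copies of $A[\delta^{-1}]$. As $\Bbbk[\delta^{\pm1}]$ is a principal ideal domain, there is also an isomorphism $\beta\in\Hom(F,P)\otimes\Bbbk[\delta^{\pm1}]$.

Put $g=\beta^{-1}\alpha\in GL_d(\Bbbk(\!(\delta)\!))$. Every element of $1+\delta\Bbbk[[\delta]]$ is a $d$th power. So, after multiplying $\alpha$ by a scalar and $\beta$ by a diagonal matrix, we may assume $\det g=1$. The group $SL_d(\Bbbk[\delta^{\pm1}])$ is dense in $SL_d(\Bbbk(\!(\delta)\!))$, while the unit group of $\End(F)\otimes\Bbbk[[\delta]]$ is open in $GL_d(\Bbbk(\!(\delta)\!))$. Write $g=g_1g_2$ with $g_1$ and $g_2$ in these two groups respectively. Then $\beta g_1=\alpha g_2^{-1}$ and its inverse are defined over $\Bbbk[\delta]$. Thus $P\cong F$.

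For $m>n$, let $x$ and $y$ be the quantum minors on the rows $1,\dots,n$ and $1,\dots,n-1,n+1$. They are invariant, and $xy=\omega yx$ with $\omega=q^{\pm1}$. By the first fundamental theorem for $SL_n$, the multidegrees occurring in $A^\U$ lie in the cone $0\leq nd_i\leq\sum_jd_j$, and the nonzero components on the face
\[
d_1=\dots=d_{n-1}=d_n+d_{n+1},\qquad d_i=0\quad(i>n+1)
\]
are one dimensional. They are therefore spanned by the monomials $x^ay^b$. Projection onto this face is a retraction of $A^\U$ onto a quantum plane. By Lemma \ref{plane} and its left-handed version, $A^\U$ has a projective module which is not free. So $A$ does not have the Serre property.

(2) Since $A=S_q(V)$ is an equivariant retract of $S_q(V^m)$, we may take $m=1$. Let $L$ be the spin module. Then $V\otimes L=L\oplus L'$ with $L'$ simple, so $\End(A\otimes L)_1$ is spanned by one element $\varphi\neq0$. The module $A_2$ is the sum of $\Bbbk$ and the Cartan square of $V$, and the highest weight of the latter is not a weight of $\End_\Bbbk(L)$. Hence $\End(A\otimes L)_2$ is one dimensional.

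Consider the composite $A\otimes L\to A\otimes L'\to A\otimes L$ of two nonzero maps of degree one. Projecting $A_2$ onto $\Bbbk$ gives a nondegenerate pairing on $V$, and turns this composite into a product of nonzero maps $L\to V\otimes L'\to L$. That product is nonzero, because $L$ has multiplicity one in $V\otimes L'$. Thus all of $\End(A\otimes L)_2$ factors through $A\otimes L'$, and $\varphi^2=0$ in $\cB_{\Omega(L)}$. By Corollary \ref{criterion} and Example \ref{linear-trace}, $\tK_0(\cP_{\Omega(L)})$ contains $\Bbbk$.
\end{proof}

\begin{remark}
The argument for $m<n$ applies whenever the endomorphism algebras in $\cF$ are finite dimensional. This includes $S_q(V)$ for the natural module of $\U_q(sp_{2n})$. We have not treated the other symplectic examples of \cite{LZ}, or the even orthogonal ones.
\end{remark}

\end{document}
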